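\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{A power-law bound on the length of the noodle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a uniform meandric system, finite or infinite, the component of a given vertex has at least $k$ vertices with probability at most $Ck^{-c}$, where $c,C>0$ are absolute constants. Hence the longest loop in a system of size $n$ is smaller than $n$ by a power of $n$, and the infinite noodle does not exist. The proof rests on an exact colour-switching symmetry of partially explored systems.
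\end{abstract}

\maketitle

\section{Introduction}

A meandric system of size $n$ is a pair of non-crossing perfect matchings of the points $0,\dots,2n-1$, one drawn above the line and one below. The arcs close up into disjoint loops. We write $\prob_n$ for the uniform law on these $\mathrm{Cat}_n^2$ systems, and $|\Cr(x)|$ for the number of vertices in the component of $x$. By rotation, its law does not depend on $x$. In the infinite model of Curien, Kozma, Sidoravicius and Tournier \cite{CKST}, whose law we denote by $\prob_\infty$, each integer receives an upper and a lower parenthesis, all independent and fair, and the parentheses are paired on each side. There a component could a priori be a bi-infinite path, called an \emph{infinite noodle}.

\begin{theorem}\label{thm}
There exist $c,C>0$ such that, for all $n\in\{1,2,\dots\}\cup\{\infty\}$ and all $k\ge1$,
\[\prob_n\big(|\Cr(0)|\ge k\big)\le Ck^{-c}.\]
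In particular there is almost surely no infinite noodle, and the length $L_n$ of the longest loop in a system of finite size $n$ satisfies
\[\prob_n\big(L_n\ge s\,n^{1/(1+c)}\big)\le 2C\,s^{-1-c}\qquad\text{for all }s\ge1.\]
\end{theorem}

The exponent given by the proof is small, and we do not compute it. The theorem bears on two lines of earlier work.

\medskip
\paragraph{\textsc{The infinite noodle}.}
It is proved in \cite{CKST} that the number of infinite paths is almost surely $0$ or almost surely $1$, and it is conjectured there that it is $0$. F\'eray and Th\'evenin \cite{FT} showed that $\prob_\infty$ is the local limit of $\prob_n$ seen from a uniform vertex, and deduced a law of large numbers for the number of loops. The conjecture is recorded as open in \cite{FT,BGP}. Theorem~\ref{thm} proves it with a polynomial rate, uniformly in the size of the system.

\medskip
\paragraph{\textsc{Critical exponents}.}
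Kargin \cite{Kar} proved that $L_n$ grows at least logarithmically and observed an exponent close to $4/5$ in simulations. Borga, Gwynne and Park \cite{BGP} interpreted the model as a critical percolation on a random planar map, and conjectured that it converges to $\mathrm{CLE}_6$ on $\sqrt2$-Liouville quantum gravity. They proved the lower bounds
\[L_n\ge n^{1/d-o(1)}\ \text{with high probability},\qquad \prob_\infty(|\Cr(0)|\ge k)\ge k^{-(d-1)-o(1)},\]
where $d\in(3.55,3.64)$ is the dimension of that surface. We know of no published upper bound on $L_n$ of order $o(n)$. Theorem~\ref{thm} provides polynomial upper bounds for both quantities. Thus the tail of $|\Cr(0)|$ lies between two negative powers of $k$, and $\log L_n/\log n$ stays away from $0$ and from $1$. For Bernoulli percolation such upper bounds come from Russo--Seymour--Welsh theory and positive association. No such inequality is known for the law of the meandric system, and the simulations of Wei \cite{Wei} suggest that natural crossing events are negatively correlated.

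\medskip
\paragraph{\textsc{Proof sketch}.}
Call a loop big if it has at least $k$ vertices. We show that the number of big loops is, on average, at least a constant times their total length divided by $k$. A fixed fraction of that length then belongs to loops of length $O(k)$, and the theorem follows by iteration.

The main tool, introduced in \S\ref{sec:partial}, is to reveal some arcs and rotate all the others by one step. This \emph{switch} preserves the law and exchanges black and white in the unexplored part. In \S\ref{sec:neigh} we show that if big loops were too few, a typical piece of one would have no other big loop beside it. Indeed, planarity would force the two loops to run together for a long time, which the switch makes unlikely. In \S\ref{sec:cut} we show that such a neighbour is nevertheless present with probability bounded below. We explore from the tip of the piece until we come upon a long path, and use two successive switches to detach that path as a separate loop.

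The switch is modelled on colour switching in site percolation \cite{ADA}; see \cite{CGHP} for a related device in loop models. The parity symmetry of meandric systems, and the two ways of pairing consecutive ends along a boundary, are used in \cite{BGP} for the half-plane. As in \cite{CKST}, we combine local modifications with counting arguments in the spirit of Burton and Keane \cite{BK}. The only outside result we need is the local limit \cite[Proposition 5]{FT}, to pass to $n=\infty$.

\medskip
The value of the exponent remains open. The prediction is the following.

\begin{conjecture*}[\cite{BGP}]
With probability tending to one, $L_n=n^{\alpha+o(1)}$, where $\alpha=(3-\sqrt2)/2$.
\end{conjecture*}

\section{Partial configurations}\label{sec:partial}

Until the last paragraph of the paper, all systems are finite. We close the line into the equator of a sphere, so that the vertex set is $\Z/2n\Z$. Distance and adjacency refer to the equator unless stated otherwise. The \emph{segment} $[x,x+1]$ is black if $x$ is even and white if $x$ is odd. Every arc joins vertices of opposite parity. Hence the colours extend to a checkerboard colouring of the complement of the loops, and we may orient all loops upwards at even vertices. A \emph{face} is a component of the complement of the loops and the equator. A loop \emph{meets} a vertex $y$ if it borders one of the faces around $y$.

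Our local modifications add vertices, so we randomise the size. Fix $N$, choose $n\ge1$ with probability proportional to $2^{-|n-N|}$, and let $\omega$ be a uniform system of size $n$. Its law $\prob$ satisfies $\prob\ge\frac13\prob_N$. Since $\mathrm{Cat}_{n+1}\le4\,\mathrm{Cat}_n$, adding two vertices divides the probability of a system by at most $32$. This gives the \emph{finite energy} property: if a map from an event $A$ to an event $B$ adds a bounded number of vertices and has fibres of bounded size, then $\prob(A)\le C\prob(B)$.

Let $\gamma=(\gamma_i)_{i\in\Z}$ be the oriented loop through $\gamma_0=0$, and let $|\gamma|$ be its number of vertices. We write $\gamma[i,j]$ for the path $(\gamma_i,\dots,\gamma_j)$. The law $\prob$ is preserved by moving the origin to a uniform even vertex, or to $\gamma_i$ for a fixed even $i$. Fix an even $k\ge2$, call a loop \emph{big} if it has at least $k$ vertices, and set
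\[\theta=\theta(k)=\prob(|\gamma|\ge k),\qquad
\nu=\E\big[|\gamma|^{-1};\,|\gamma|\ge k\big]=\E\Big[\frac{\#\{\text{big loops}\}}{2n}\Big].\]
Note that $\prob(k\le|\gamma|\le L)\le L\nu$ for every $L$. Our aim is the inequality
\begin{equation}\label{eq:main}
\theta\le C\,k\nu .
\end{equation}
Constants may change from line to line, but they never depend on $k$ or $N$.

We begin with a consequence of planarity. For $t\ge k$, let $D_t$ be the largest number of vertices of $\gamma$ which are pairwise at least $t$ steps apart along $\gamma$, and each of which is within distance $2$ of a vertex of $\gamma[-t,t]$.

\begin{lemma}\label{lem:planar}
We have $\E[D_t;\,|\gamma|\ge t]\le C\theta$.
\end{lemma}

\begin{proof}
Take a loop of length at least $t$ and cut it into $m$ consecutive blocks with lengths in $[t,2t)$. From a vertex $y$ of the loop, follow the equator on either side of the loop until it returns to the loop. This defines two matchings $\phi_1,\phi_2$, one for each side, both non-crossing for the cyclic order of the loop. Each induces an outerplanar simple graph on the blocks, so its degrees $d_i(B)$ sum to at most $4m$.

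Two distinct vertices of the loop at distance at most $2$ are either matched by some $\phi_i$ or equal to $\phi_1(y),\phi_2(y)$ for some $y$. As $y$ runs through a block $B$, the blocks other than $B$ that contain $\phi_i(y)$ appear in monotone order. So these $y$ produce at most $d_1(B)+d_2(B)$ pairs of blocks both different from $B$. Altogether $O(m)$ pairs of blocks come within distance $2$.

The path $\gamma[-t,t]$ lies in the block of the origin and its two neighbours, and a block contains at most two of the vertices counted by $D_t$. Hence $D_t$ has bounded average over the even origins on the loop.
\end{proof}

We now define the switch. Let $X$ be a non-empty set of arcs of $\omega$, called \emph{explored}. A vertex is explored if at least one of its arcs is, and it is a \emph{tip} if exactly one is. A \emph{run} is a maximal interval of unexplored vertices. A half-edge is a vertex together with a hemisphere, and it is \emph{free} if its arc is unexplored.

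The arcs of $X$ cut the two hemispheres into cells. For a free half-edge $h$, let $\rho h$ be the next free half-edge of the same cell, in the direction of increasing labels. If $x$ and $x+1$ are both unexplored, $\rho$ sends the half-edges at $x$ to those at $x+1$. All other pairs $(h,\rho h)$ are called \emph{corners}. Let $x,x'$ be the vertices of $h,\rho h$. The half-edges between them in that hemisphere are matched among themselves, so $x$ and $x'$ have opposite parity. The segments $[x,x+1]$ and $[x'-1,x']$ thus have the same colour, which we call the colour of the corner.

Given a sign $\eps\in\{+1,-1\}$, an unexplored vertex $x$ is a \emph{pin} if $x+\eps$ is explored, and is \emph{inner} otherwise. Cutting the union of the unexplored arcs at the pins leaves some loops without pins and some paths, the \emph{strands}. The ends of the strands are the free half-edges at pins and tips. These are the first members of the corners if $\eps=+1$, and the second members if $\eps=-1$. In this way each corner carries exactly one strand end.

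\begin{lemma}[Switch]\label{lem:switch}
Fix $n$ and $X$. There is an involution on the pairs $(\omega,\eps)$ with $\omega\supset X$ which changes the sign, maps strands to strands and maps loops without pins to loops without pins. Each of these curves has its inner vertices shifted by $\eps$ and its orientation reversed. Each strand keeps its two corners.
\end{lemma}

\begin{proof}
Replace every unexplored arc $\{h,h'\}$ by $\{\rho^{\eps}h,\rho^{\eps}h'\}$, and $\eps$ by $-\eps$. This rotates the non-crossing matching of each cell, and it is an involution. The two half-edges at an inner vertex $x$ go to the two half-edges at $x+\eps$, which is inner for $-\eps$. A strand end goes to the other member of its corner. Orientations are reversed because $\rho$ changes parity.
\end{proof}

We call the two pairs exchanged by the switch the two \emph{versions}. They have a simple picture. The \emph{wall} of $X$ is the union of the explored arcs and of the segments with both endpoints explored. Let $U$ be a simply connected component of its complement. A run in $U$, extended by one segment at each end, is a crosscut of $U$. The endpoints of these crosscuts, and the tips whose free half-edge enters $U$, are the \emph{ports} of $U$. Each port is located at an explored vertex, its \emph{base}. When we walk along the wall from one port to the next, we stay in a single face and travel between the two half-edges of a corner. Hence ports and corners alternate around $U$, and
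\begin{equation}\label{eq:meet}
\text{the loop containing a strand meets the bases of the ports flanking its corners.}
\end{equation}
The endpoint of a crosscut in direction $\eps$ is called \emph{pinned}. The vertex next to it is a pin, whose two half-edges are the strand ends of the two flanking corners.

Detach the strands from the pins and tips, and lead each end to the middle of its corner. Together with the loops without pins, this gives a family of disjoint curves in $U$, the \emph{diagram}. By the proof of Lemma~\ref{lem:switch}, both versions have the same diagram, crossing the equator in the same way. A version is recovered by adding short connections along the wall. Each corner is connected through exactly one of its two ports, either to a tip or, across a pinned port, to the next corner. The switch makes it use the other port.

The \emph{sites} of a crosscut are its two ports and the inner vertices between them. In each version, consecutive sites stand for consecutive vertices: a pinned port stands for its pin, and an unpinned port for its base. A \emph{region} is a component of $U$ minus the strands of the diagram.

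The colour of the corners changes exactly at the tips. If $U$ has two tips $a,b$, its boundary therefore has a black side and a white side, and an unexplored path $\eta$ joins $a$ to $b$. The other ports take the colour of their side.

\begin{lemma}\label{lem:two}
Suppose that $U$ has exactly two tips.
\begin{enumerate}
\item[(a)] A strand joining the two sides lies on $\eta$ in both versions.
\item[(b)] A strand with both ends on one side lies, in at least one version, on a loop disjoint from $\eta$.
\item[(c)] For each region, there is one version in which its pinned ports are exactly its black ports. In the other version they are exactly its white ports.
\end{enumerate}
\end{lemma}

\begin{proof}
With the short connections drawn on the boundary, $\eta$ is a simple curve from $a$ to $b$ in a closed disc. A loop disjoint from it cannot touch both sides, which gives (a). The curve visits each side in order from $a$ to $b$. This prescribes the orientation of any one-sided strand on $\eta$, and the switch reverses that orientation. This gives (b).

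For (c), number the ports of each side by the number of corners separating them from $a$. Two ports of a region have an even number of corners between them, so their numbers have the same parity. The pinned ports are the even ones on the side to which $a$ is connected, and the odd ones on the other side. The side to which $a$ is connected changes with the version.
\end{proof}

The last tool is a local modification. A \emph{clasp} of a curve $A$ by another curve $B$ consists of four consecutive vertices lying on $B,A,A,B$, the middle two being joined by an arc. Its colour is the common colour of its two outer segments. The point of a clasp is that each curve is adjacent to the other in both directions, so it produces pins for either sign.

\begin{lemma}\label{lem:clasp}
In a system or a diagram, let $s$ be a segment, and let $\alpha,\beta$ be arcs of distinct curves $A,B$, each bordering one of the two faces adjacent to $s$. An isotopy moving only $\alpha$ and $\beta$ creates six vertices in $s$, in the order $B,B,A,A,B,B$, the middle four forming a clasp. Given the result and the position of these vertices, the original has a bounded number of possibilities.
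\end{lemma}

\begin{proof}
Push a thin finger of $\beta$ across $s$. This creates two vertices joined by a small arc. One of the two outer parts of $s$ is still adjacent to a face bordered by $\alpha$, and we push a finger of $\alpha$ across that part. Both faces adjacent to that part were bordered by pieces of $\beta$, and only one has been split. So we can push a second finger of $\beta$ across $s$, on the other side of the finger of $\alpha$. Retracting the three fingers undoes the construction.
\end{proof}

\section{Neighbouring loops}\label{sec:neigh}

Let $M_w$ be the event that $\gamma$ is big and another big loop meets a vertex of $\gamma[0,w]$. The goal of this section is to show that, for every integer $K\ge1$ and every $\delta>0$,
\begin{equation}\label{eq:upper}
\prob(M_{Kk})\le\delta\,\theta+C(K,\delta)\,k\nu .
\end{equation}
The main step is that a single loop is unlikely to follow $\gamma$ for long.

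\begin{lemma}\label{lem:follow}
Condition on $n$ and $\gamma$. Fix a colour and consecutive disjoint subpaths $W_1,\dots,W_m$ of $\gamma$, with $m\ge8$. For every $r\ge1$, the probability that some single loop has a clasp of $\gamma$ of that colour in every $W_i$ is at most $2^{-r}+Cr^2/m$.
\end{lemma}

\begin{proof}
Say the colour is black, and start from $X_1=\gamma$. The sets of ports of different components on the black side of the wall do not cross. So at most one such component $U$ has a port based in every $W_i$, and we may assume that it exists. Order its ports and corners along $\gamma$, starting from the first port based in $W_1$. Let $P_i$ be the set of corners of $U$ that flank a port based in $W_i$.

Take independent uniform indices $i_1,\dots,i_r\in\{3,\dots,m-2\}$ and independent fair signs $\eps_1,\dots,\eps_r$. At step $s$, form the strands of $(X_s,\eps_s)$, and obtain $X_{s+1}$ by adding those that end at a corner belonging to $P_{i_s}$. Say that the step \emph{passes} if the following three conditions hold.
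\begin{itemize}
\item All elements of $P_{i_s}$ are still corners of $X_s$.
\item The added strands end only at original corners of $U$.
\item With the sign $\eps_s$, the last of these end corners is connected through its later port.
\end{itemize}
Given the indices and the earlier steps, $\omega$ is uniform among the systems containing $X_s$. The switch preserves the first two conditions and the last end corner, and it negates the third condition. So all $r$ steps pass with probability at most $2^{-r}$.

Suppose now that a loop $\lambda$ has a black clasp in every $W_i$. Choose one such clasp for each $i$, and one of its outer segments. These $m$ segments cut the annulus between $\gamma$ and $\lambda$ into closed pieces $\Omega_1,\dots,\Omega_m$, where $\Omega_i$ follows the $i$th segment. The \emph{zone} of $i$ is $\Omega_{i-2}\cup\dots\cup\Omega_{i+1}$.

For $X=\gamma$ and either sign, $\lambda$ has a pin next to every $W_i$. Its strands join its successive pins, and enclose all other strands that end between those pins. Hence the strands ending in $P_i$, and the vertices of their corners, lie in the zone of $i$. The last of their corners is the one just before the first pin of $\lambda$ next to $W_{i+1}$, and it is connected through its later port. So the first step passes.

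Say that two pieces \emph{conflict} if they contain equal or adjacent vertices outside $\gamma$. If there is no conflict between the zones of $i_1,\dots,i_r$, then no step alters the strands or corners used by a later one, and all steps pass. A conflict between pieces at cyclic distance more than $2$ requires a segment joining two vertices of $\lambda$ on the side away from $\gamma$. Such segments do not cross, so there are $O(m)$ conflicting pairs. Given $\omega$, the chosen zones therefore conflict with probability at most $Cr^2/m$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
Let $m,I$ be large integers, $w_0=(K+2)k$ and $L=m^Iw_0$. Loops with $k\le|\gamma|<L$ contribute at most $L\nu$. We therefore work with the restriction $\prob'$ of $\prob$ to $\{|\gamma|\ge L\}$, whose mass is at most $\theta$. Let $Q(w)$ be the event that $\gamma[0,w-1]$ has a black clasp by a big loop, and define $\widetilde Q(w)$ likewise with white.

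Suppose that $M_{Kk}$ holds but neither $Q(w_0)$ nor $\widetilde Q(w_0)$ does. Take a big loop meeting $\gamma_i$, with $0\le i\le Kk$, and apply Lemma~\ref{lem:clasp} to that loop and the arc from $\gamma_i$ to $\gamma_{i+1}$. In the image, $\gamma[0,w_0-1]$ has a clasp by a big loop, and every such clasp contains a new vertex. The fibres are thus bounded, and finite energy gives
\[\prob'(M_{Kk})\le C\,\prob'(Q(w_0))+C\,\prob'(\widetilde Q(w_0)).\]
We bound the first term; the second is treated identically.

The function $f(w)=\prob'(Q(w))$ is increasing and at most $\theta$. So $f(mw)-f(w)\le\theta/I$ for some $w=m^iw_0$ with $0\le i<I$. Cut $\gamma[0,mw-1]$ into $m$ subpaths $W_1,\dots,W_m$ of $w$ vertices. For each of them, the event that it has a black clasp by a big loop is contained in $Q(mw)$ and has measure $f(w)$. Hence all $m$ events hold on a set of measure at least $f(w_0)-m\theta/I$. On this set, either Lemma~\ref{lem:follow} applies, or $\gamma[0,mw-1]$ has black clasps by two different big loops.

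To bound the second possibility, go around a big loop and list the big loops that clasp it on its black side. By planarity the resulting cyclic word has no subsequence $\lambda\lambda'\lambda\lambda'$ with $\lambda\ne\lambda'$. If it uses $d$ letters, it therefore changes letter at most $2d$ times. The adjacency graph of the big loops is planar, so the numbers $d$ sum to at most six times the number of big loops. Each change of letter lies in $\gamma[0,mw-1]$ for at most $mw\le L$ of the $n$ even origins. The second possibility thus has measure at most $24L\nu$, and
\[f(w_0)\le\Big(\frac mI+2^{-r}+\frac{Cr^2}m\Big)\theta+24L\nu .\]
It remains to choose $r$, then $m$, then $I$ large enough.
\end{proof}

\section{Cutting off a loop}\label{sec:cut}

We now prove the complementary estimate: for some absolute constants $K$ and $C$,
\begin{equation}\label{eq:lower}
\theta\le C\,\prob(M_{Kk})+C\,k\nu .
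\end{equation}
Throughout the section we work on $\{|\gamma|>k\}$, and we put $H=\gamma[-k,0]$ and $b=\gamma_{-k}$. Let $\eps_0,\eps_1,\dots$ be independent fair signs, independent of $\omega$. We explore $\omega$ in stages. Stage $j$ starts from the following data.
\begin{itemize}
\item An explored set $X_j$, made of a path $\gamma[-k,\tau_j]$ and some complete loops. Its tips are $a_j=\gamma_{\tau_j}$ and $b$.
\item A simply connected component $U_j$ of the complement of its wall, containing all unexplored arcs.
\item An interval of \emph{active} corners, which includes the two corners flanking $a_j$. The other corners are \emph{idle}. They are corners of $U_0$, and their ports are based on $H$.
\end{itemize}
Intervals of corners refer to the boundary of $U_j$ cut open at $b$. Initially, $U_0$ is the component of the complement of the wall of $H$ that contains the rest of $\gamma$. The set $X_0$ consists of all arcs outside $U_0$, and only the two corners flanking $a_0=0$ are active.

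At stage $j$ we form the strands with the sign $\eps_j$, and call a strand active if one of its corners is. If an active strand ends at a corner flanking $b$, the stage is \emph{final} and all arcs become explored.

Otherwise, let $I_j$ be the smallest interval containing the corners of the active strands. Every corner of $I_j$ is an end of an active strand or is enclosed by one. So the corners of $I_j$ are paired among themselves, and we add all their strands to $X_j$. The two ports $p,q$ bounding $I_j$ have opposite colours and belong to one region $F$. By Lemma~\ref{lem:two}(c), exactly one of them is pinned. Its pin is the only way for $\gamma$ to leave the added strands, and it becomes the tip $a_{j+1}$; in particular $\tau_{j+1}>\tau_j$.

Let $U_{j+1}$ be the component of the complement of the new wall that contains the rest of $\gamma$, and let $X_{j+1}$ consist of all arcs outside it. This component is simply connected because the new parts of the wall are attached to the old one. A corner outside $I_j$ stays idle if neither of its two vertices has just been explored. All other corners of $U_{j+1}$ are active.

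The active corners again form an interval. Indeed, if a corner stays idle, join it to $b$ by a crosscut in $U_{j+1}$. All new parts of the wall lie on one side of this crosscut, so all corners between the given one and $b$ stay idle too.

The \emph{history} at stage $j$ is the sequence $(X_0,\eps_0,\dots,\eps_{j-1},X_j)$, recorded without the lengths of the runs of $X_j$. After the final stage it records the whole system. The construction only uses the explored arcs and the adjacencies between explored vertices. So the history is unaffected by a change of the arcs in $U_j$, or by the insertion of vertices in its diagram. In particular, \emph{switching at stage $j$}, that is, applying Lemma~\ref{lem:switch} to $X_j$ and $(\omega,\eps_j)$, preserves both the law and the history at stage $j$. Whether the stage is final, the interval $I_j$ and the region $F$ are the same in both versions.

For a non-final stage, the \emph{frontier} is the set of outermost strands of $I_j$. They form the boundary of $F$ from $p$ to $q$ on the side away from $b$. The component of $U_j$ minus the frontier that has $b$ as a port is said to lie \emph{beyond} the frontier; all arcs of $U_{j+1}$ lie there. A site is \emph{marked} if it is an inner vertex of the frontier, or a port of $F$ between $p$ and $q$, these two included.

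\begin{lemma}\label{lem:frontier}
Suppose that stage $j$ is not final.
\begin{enumerate}
\item[(a)] Each marked site stands, in at least one version of stage $j$, for a newly explored vertex of $\gamma[\tau_j,\tau_{j+1}]$.
\item[(b)] Let $x$ be unexplored in $X_{j+1}$ and adjacent to an explored vertex $y\notin H$. Then $y$ corresponds to a marked site next to the site of $x$.
\item[(c)] If $x$ is unexplored in $X_j$, and $x+\eps_j$ is explored and not in $H$, then $x$ is explored in $X_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Along the frontier we find the ports of one colour, then either $a_j$ or a strand joining the two sides, and then the ports of the other colour. In the version where the black ports of $F$ are pinned, the marked black ports and the frontier strands next to them form a path ending at $a_{j+1}$. The same holds for white in the other version.

(b) The open segment from $x$ to $y$ lies in $U_{j+1}$. If $y$ is newly explored, it must therefore lie on an added strand. If $y$ was explored earlier, it is the base of a port that flanks no idle corner. This port lies between $p$ and $q$, and it is unpinned because $x$ is still unexplored. In both cases the site is reached from beyond the frontier, so it is marked.

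(c) The port of the pin $x$ is not based on $H$, so the corners flanking it are active.
\end{proof}

Fix an integer $t\ge k$, and let $M$ be the event that a big loop other than $\gamma$ meets a vertex of $\gamma[-k,t+8]$. Let $O_j$ be the event that:
\begin{itemize}
\item stage $j$ is reached and is not final, and $\tau_{j+1}<t$ in both of its versions;
\item some active strand of stage $j+1$ has $k$ successive vertices at distance at least $3$ from all vertices explored in $X_{j+1}$.
\end{itemize}
The next lemma detaches such a strand. A single switch would suffice if its two ends had the same colour. We arrange this by an earlier switch, which changes the colour of the frontier and leaves the colours along $H$ as they are.

\begin{lemma}\label{lem:cut}
We have $\prob\big(\bigcup_jO_j\big)\le C\,\prob(M)$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the event that the history at stage $j$ implies $M$. These events increase with $j$ and are contained in $M$. We shall prove that, for each history $\mathfrak h$ at stage $j$,
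\begin{equation}\label{eq:hist}
\prob(\mathfrak h\cap O_j)\le C\,\prob(\mathfrak h\cap\Sigma_{j+2}).
\end{equation}
Summing over the histories that do not imply $M$ gives $\prob(O_j\setminus\Sigma_j)\le C\prob(\Sigma_{j+2}\setminus\Sigma_j)$, and summing over $j$ then proves the lemma.

\smallskip
\emph{Step 1: passing to the diagram of stage $j$.}
Call an inner vertex of this diagram \emph{clean} if neither neighbouring site is marked. Let $S_j$ be the event that the first condition of $O_j$ holds, and that some curve $\zeta$ beyond the frontier has $k$ successive clean vertices and one of the following properties:
\begin{enumerate}
\item[(i)] some inner vertex of $\zeta$ is not clean;
\item[(ii)] some port flanking an end corner of $\zeta$ is marked or is next to a marked site.
\end{enumerate}
We claim that $\prob(\mathfrak h\cap O_j)\le2\prob(\mathfrak h\cap S_j)$.

On $O_j$, switch at stage $j+1$ if necessary to make $\eps_{j+1}=\eps_j$. This preserves the first condition of $O_j$, and the $k$ vertices remain at distance at least $2$ from the explored ones. They are therefore clean. Since the signs agree, the unexplored pins of stage $j$ are still pins. So the active strand is part of a single curve $\zeta$ beyond the frontier.

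Consider its active end. If this end is at an inner vertex of $\zeta$, then (i) holds by Lemma~\ref{lem:frontier}(b). Otherwise it is an end of $\zeta$, at a corner outside $I_j$ that did not stay idle. One vertex $y$ of that corner has just been explored. The face running along the corner is contained in $U_{j+1}$ and has $y$ on its boundary, so $y$ lies on an added strand. Its site is a port flanking the corner or is next to such a port. It is thus reached from beyond the frontier, and is marked. This is (ii), and the claim follows.

\smallskip
\emph{Step 2: inserting clasps.}
A \emph{witness} is a path of at least $k$ clean vertices on a curve $\zeta$ beyond the frontier, with the following two extremities. In one direction the path leads directly into a clasp of $\zeta$ by a frontier strand, formed of inner vertices. In the other direction it leads directly to another such clasp or to an end of $\zeta$. Let $T_j$ be the event that stage $j$ is reached and is not final, that $\tau_{j+1}<t+8$ in both versions, and that a witness exists. We map $S_j\setminus T_j$ into $T_j$.

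If (i) holds, take a maximal clean path of $\zeta$ with at least $k$ vertices. In one or both directions it is followed by a vertex $x$ that is not clean. For each such direction in turn, apply Lemma~\ref{lem:clasp} to a segment between $x$ and a marked site. We take for $\alpha$ the arc leading from the path to $x$, and for $\beta$ an arc of the frontier. If (i) fails, apply the lemma to the segment at the port given by (ii), with $\alpha$ the corresponding end arc of $\zeta$ and $\beta$ an arc of the frontier.

Each segment used has a marked endpoint, so no vertex of the clean path is an endpoint of it. The path stays clean and becomes a witness. The pairing of the corners is unchanged, and the frontier gains at most $8$ vertices. Hence the image lies in $T_j$.

The original had no witness. So every witness of the image, counted with its clasps, contains a new vertex or an endpoint of a segment used. There are boundedly many such witnesses, and the clasps of one of them locate all new vertices. The fibres are therefore bounded, and $\prob(\mathfrak h\cap S_j)\le C\prob(\mathfrak h\cap T_j)$ by finite energy.

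\smallskip
\emph{Step 3: two switches.}
Given $\mathfrak h$, the event $T_j$ depends only on the diagram. Choose a witness, and select a version of stage $j$ as follows.
\begin{itemize}
\item Suppose that one extremity is an end of $\zeta$. The colour of its corner is the same in both versions. The clasp is shifted by one, so its colour changes. Select the version in which the two colours agree.
\item Suppose that both extremities are clasps. Their outer segments run from the frontier into the part of $F$ outside its loops, which is connected. So the two colours agree in both versions. Using Lemma~\ref{lem:frontier}(a), select a version in which the frontier strand of one of the clasps lies on $\gamma[\tau_j,\tau_{j+1}]$.
\end{itemize}
Given the diagram, with probability $1/4$ we are in the selected version and $\eps_{j+1}=\eps_j$. Assume that this is the case.

If the witness lies outside $U_{j+1}$, it belongs to a big loop other than $\gamma$ which is entirely explored in $X_{j+1}$. This loop is adjacent to $\gamma[-k,\tau_{j+1}]$, at the end of $\zeta$ in the first case and at the clasp in the second. So $\Sigma_{j+1}$ holds.

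Otherwise the witness lies in $U_{j+1}$. By Lemma~\ref{lem:frontier}(b), its clean vertices are not pins of stage $j+1$, whereas each clasp contains a pin. The witness therefore lies in a strand $\sigma$ of stage $j+1$ that ends at its two extremities. This strand is active, because the port at a clasp is not based on $H$. Its two corners have the same colour, and one of them flanks a port based on $\gamma[-k,\tau_{j+1}]$. By Lemma~\ref{lem:two}(b), in one version of stage $j+1$ the strand $\sigma$ lies on a loop other than $\gamma$. That loop is big, it is entirely explored in $X_{j+2}$, and it meets $\gamma[-k,\tau_{j+1}]$ by \eqref{eq:meet}. So $\Sigma_{j+2}$ holds in that version.

We obtain $\prob(\mathfrak h\cap T_j)\le8\prob(\mathfrak h\cap\Sigma_{j+2})$, which completes the proof of \eqref{eq:hist}.
\end{proof}

It remains to show that, when $\gamma$ is very long, one of the events $O_j$ has a fair chance to occur.

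\begin{proof}[Proof of \eqref{eq:lower}]
Let $m\ge8$ be a large integer, to be fixed at the end, and put $L=(4m)^{m+1}k$. Consider the $m$ paths $\gamma[t,2mt]$, where $t=(4m)^ik$ and $1\le i\le m$. If $|\gamma|\ge L$, they are pairwise at least $k$ steps apart along $\gamma$, so at most $D_k$ of them have a vertex adjacent to $H$. By Lemma~\ref{lem:planar}, we can fix one of these values of $t$ such that, with $Z=\gamma[t,2mt]$, the event
\[B_1=\{|\gamma|<L\}\cup\{\text{a vertex of $Z$ is adjacent to $H$}\}\]
has probability at most $L\nu+C\theta/m$. Recall that all events are restricted to $\{|\gamma|>k\}$.

Let $B_2$ be the event that, for one of the two signs, $Z$ lies in a strand of $X_0$ with both ends on one side. By Lemma~\ref{lem:two}(b) and \eqref{eq:meet}, $M$ then holds in $\omega$ or in one of the two systems obtained by switching at $X_0$. Hence $\prob(B_2)\le3\prob(M)$. Outside $B_1\cup B_2$ we have the following property at every stage:
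\begin{equation}\label{eq:bridge}
\begin{gathered}
\text{a strand that contains a vertex of $Z$ and is not active}\\
\text{contains all of $Z$ and joins the two sides.}
\end{gathered}
\end{equation}
Indeed, such a strand has idle corners, so it is a strand of $X_0$ for the same sign, and its ends are not in $Z$.

Let $J$ be the first stage $j$ that is final or has $\tau_{j+1}\ge t$ in at least one version. Pushing a finger of the upper arc at $0$ across $[-1,0]$ maps $\{|\gamma|\ge k\}$ injectively into $\{|\gamma|>k,\ \gamma_1=-1\}$. On the latter event, if $\eps_0=+1$, the arc from $0$ to $-1$ joins the two active corners. These lie in the upper hemisphere, while the free half-edge of $b$ lies in the lower one. So stage $0$ is not final, and $\tau_1=1$ in both versions. By finite energy, $\prob(J\ge1)\ge2c_0\theta$ for an absolute constant $c_0>0$. Since $\{J=j\}$ is invariant under switching at stage $j$, the event
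\[E=\{J\ge1\}\cap\{\text{stage $J$ is final, or }\tau_{J+1}\ge t\}\]
has probability at least $c_0\theta$.

The path $Z$ is unexplored in $X_J$, because $\tau_J<t$. On $E\setminus(B_1\cup B_2)$, every strand of stage $J$ that contains a vertex of $Z$ is active. Otherwise, by \eqref{eq:bridge}, $Z$ would lie in a strand separating all active strands from $b$. Stage $J$ would then not be final, and we would have $\tau_{J+1}<t$.

For $1\le i\le m$, let $Z_i$ be the subpath of $Z$ with $k$ vertices that starts at $\gamma_{(2i-1)t}$. Let $B_3$ be the event that $J\ge1$, that $B_1\cup B_2$ fails, and that each $Z_i$ has a vertex $x_i$ within distance $2$ of a vertex explored in $X_J$. On $E\setminus(B_1\cup B_2\cup B_3)$, the event $O_{J-1}$ holds. Lemma~\ref{lem:cut} thus gives
\begin{equation}\label{eq:almost}
c_0\theta\le C\prob(M)+L\nu+C\theta/m+\prob(B_3).
\end{equation}

We finally show that $\prob(B_3)\le C\theta/m$. Put $G=\{D_t\ge m/2-1\}$, so that $\prob(G)\le C\theta/m$ by Lemma~\ref{lem:planar}. Suppose that $B_3$ holds and $J=j+1$. By \eqref{eq:bridge} and Lemma~\ref{lem:two}(a), $Z$ lies on $\gamma$ in both versions of stage $j$. By Lemma~\ref{lem:frontier}(b), each $x_i$ is within distance $2$ of $H$ or of a marked site of its crosscut. The $x_i$ are at least $t$ steps apart along $Z$. Lemma~\ref{lem:frontier}(a) now leaves two possibilities.
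\begin{itemize}
\item At least $m/2$ of the $x_i$ are within distance $2$ of $\gamma[-k,t]$. Then $G$ holds.
\item After switching at stage $j$, at least $m/2$ of the shifted $x_i$ are within distance $2$ of a newly explored vertex of $\gamma[0,t]$ in the same run of $X_j$.
\end{itemize}
In the second case the switched version lies in the following event $R_j$. We have $J>j$, the event $G$ holds, and some vertex $x=\gamma_l$ with $t\le l<|\gamma|-k$ is within distance $2$ of a vertex $y$ that is explored in $X_{j+1}$ and lies in the same run of $X_j$.

The event $R_j$ does not depend on $\eps_{j+1}$ or $\eps_{j+2}$. With probability $1/4$, both signs point from $x$ towards $y$. Then, by Lemma~\ref{lem:frontier}(c), either one of the stages $j+1,j+2$ is final or $x$ is explored in $X_{j+3}$. In both cases $J\le j+2$. Consequently
\[\prob(B_3)\le\prob(G)+\sum_j\prob(R_j)\le\prob(G)+4\sum_j\prob\big(G,\ J\in\{j+1,j+2\}\big)\le9\,\prob(G).\]

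Insert this in \eqref{eq:almost}, and fix $m$ so large that the terms $C\theta/m$ add up to at most $c_0\theta/2$. Moving the origin to $b$ shows that $\prob(M)\le\prob(M_{k+t+8})\le\prob(M_L)$. This proves \eqref{eq:lower} with $K=(4m)^{m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Combine \eqref{eq:lower} with \eqref{eq:upper}, taking $\delta$ small enough. This gives \eqref{eq:main}, say $\theta(k)\le C_0k\nu$ with $C_0\ge1$, for all even $k\ge2$. Let $\Lambda\ge2C_0$ be an integer. Splitting the expectation that defines $\nu$ at length $\Lambda k$, we get
\[\frac{\theta(k)}{C_0}\le k\nu\le\theta(k)-\theta(\Lambda k)+\frac{\theta(k)}\Lambda,
\qquad\text{hence}\qquad
\theta(\Lambda k)\le\Big(1-\frac1{2C_0}\Big)\theta(k).\]
Iteration and monotonicity yield $\theta(k)\le Ck^{-c}$ for all $k\ge1$. Since $\prob_N\le3\prob$ and the constants do not depend on $N$, the tail bound holds for all finite sizes. If $L_n\ge x$, at least $x$ vertices lie on loops of length at least $x$. Markov's inequality then gives $\prob_n(L_n\ge x)\le2Cn\,x^{-1-c}$, which is the bound on $L_n$.

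Finally, by \cite[Proposition 5]{FT}, for every $R$ the restriction of a uniform system of size $n$ to the window of radius $R$ around a uniform vertex converges in law to the restriction of the infinite model to $[-R,R]$. Under $\prob_\infty$, the event $\{|\Cr(0)|\ge k\}$ is the increasing union over $R$ of the events that this restriction contains a path through $0$ with at least $k$ vertices. Each of these has probability at most $Ck^{-c}$, and so does their union.
\end{proof}

\end{document}
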